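\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Cr}{\mathcal C}
\newcommand{\semi}{\mathsf s}
\newcommand{\He}{\mathrm{He}}
\newcommand{\tk}{\tilde\kappa}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Critical points of spherical spin glasses]{Distribution of the number of critical points\\ for spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit law of the number of critical points of the spherical mixed $p$-spin Hamiltonian, for every non-quadratic mixture without external field. Divided by its mean, this number converges to an explicit lognormal variable, which is constant exactly when the mixture has no quadratic term. We also treat critical points with radial derivative above a threshold, and deduce that quenched and annealed complexities agree for local maxima and for saddles of every proportional index. The proof adapts the Wiener chaos analysis of the nodal area in \cite{C}: boundedly many chaoses carry almost all of the variance, and each of them is a polynomial in asymptotically Gaussian statistics. The main estimate is a dimension-free bound for the chaotic projections of the absolute determinant of a GOE matrix.
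\end{abstract}

\maketitle

\section{Introduction and framework}

\subsection{Spherical spin glasses and their critical points}

Let $N=n+1$ and let $\mathcal S^n\subset\R^N$ be the unit sphere. The spherical mixed $p$-spin Hamiltonian is the random function
\[
H(x)=\sum_{p\ge2}\gamma_p\sum_{i_1,\dots,i_p=1}^N g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},\qquad x\in\mathcal S^n,
\]
where the $g_{i_1\dots i_p}$ are independent standard Gaussians and the numbers $\gamma_p\ge0$ do not depend on $n$. Its covariance is $\xi(\langle x,x'\rangle)$, where $\xi(r)=\sum_p\gamma_p^2r^p$ is the \emph{mixture}. The model is \emph{pure} if only one $\gamma_p$ is non-zero.

We assume that $\xi$ has radius of convergence larger than $1$, and that $\gamma_p>0$ for some $p\ge3$ (a generic quadratic form has exactly $2N$ critical points). Multiplying $H$ by a constant, we normalise $\xi'(1)=1$, and we set
\[
b=\xi''(1)>1,\qquad \kappa=\xi''(0)\in[0,1),\qquad v=1+1/b\in(1,2).
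\]

Let $Y(x)=b^{-1/2}\frac{d}{dt}H(tx)|_{t=1}$ be the normalised \emph{radial derivative}. At a fixed point, the spherical gradient is a standard Gaussian vector of $\R^n$, and the spherical Hessian is $\sqrt b\,(M_n-Y)$. Here $M_n$ is a GOE matrix, whose spectrum fills $[-2\sqrt n,2\sqrt n]$, and $Y$ is centred Gaussian with variance $v$. The gradient, $M_n$ and $Y$ are independent. Thus $Y$ governs the index of a critical point; in a pure model it is also proportional to the energy.

We study the total number $\Cr_n$ of critical points of $H$ on $\mathcal S^n$ and, for $\ell\ge0$, the number $\Cr_n(\ell)$ of those with $Y(x)\ge\ell\sqrt N$.

\subsection{Annealed and quenched complexity}

Let $\semi$ be the semicircle law on $[-2,2]$. For $\ell\in\R$ choose $\zeta=\zeta(\ell)\in\mathbb C$ with $\zeta+1/\zeta=\ell$ and $|\zeta|\le1$, and put
\begin{equation}\label{phi}
\phi(\ell)=\frac12+\int\log|\ell-x|\,d\semi(x)=\frac{1+\Re\zeta^2}{2}-\log|\zeta|=\min_{u\ge2}\Big\{\frac12\log(u-1)+\frac{\ell^2}{2u}\Big\}.
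\end{equation}
The minimum is attained at $u=1+|\zeta|^{-2}$. We have $\phi(\ell)=\ell^2/4$ on $[-2,2]$, and $\phi'(\ell)=\Re\zeta\le\ell/2$ for $\ell\ge0$. Define
\[
\Theta_u(\ell)=-\frac12\log(u-1)+\phi(\ell)-\frac{\ell^2}{2u},\qquad \Theta=\Theta_v.
\]
The Kac--Rice computations of \cite{F,ABC,AB} give the \emph{annealed complexity}
\[
\frac1n\log\E[\Cr_n]\to\Theta(0)=\frac12\log b,\qquad \frac1n\log\E[\Cr_n(\ell)]\to\Theta(\ell).
\]
The function $\Theta$ decreases on $[0,\infty)$ and vanishes at one point $\ell_0>2$.

The mean of an exponentially large variable may be produced by rare samples. It is therefore a basic problem to decide whether these formulas describe a typical landscape, that is, whether the \emph{quenched complexity} $\frac1n\log\Cr_n$ has the same limit. A finer problem is to find the limit law of $\Cr_n/\E[\Cr_n]$.

\subsection{Prior work on this model}

\subsubsection{Pure models}
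Subag \cite{S1} proved that $\Cr_n(\ell)/\E[\Cr_n(\ell)]\to1$ for every $p\ge3$ and $2<\ell<\ell_0$. In this range the Hessian has a spectral gap. Almost all critical points, however, have Hessian eigenvalues accumulating at zero. For these, Subag and Zeitouni \cite{SZ} obtained the same conclusion when $p\ge32$. For systems of independent random polynomials, concentration of the number of zeros was proved in \cite{S2}.

\subsubsection{Mixed models}
Ben Arous, Subag and Zeitouni \cite{BSZ} matched the first two moments on the exponential scale, for deep critical points of mixtures close to a pure one. Belius and Schmidt \cite{BS} did so for arbitrary mixtures, for local maxima with a given radial derivative. Through the Paley--Zygmund inequality, such a match produces the expected number of points only with probability $e^{-o(n)}$. Replica computations \cite{K} indicate that the annealed value can be wrong when energy and radial derivative are both prescribed. To our knowledge, neither the quenched total complexity nor a limit law was known for a general mixture.

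\subsubsection{Chaos expansions}
Our method comes from nodal geometry. Following \cite{MPRW}, Cammarota \cite{C} found the law of the nodal area of arithmetic random waves in two steps. A second moment estimate, taken from \cite{BM}, locates the variance in the fourth Wiener chaos. That projection is then reduced to a polynomial in a few asymptotically Gaussian statistics, which gives a non-Gaussian limit. We carry out both steps with the dimension, rather than the eigenvalue, as the large parameter.

\section{Main results and outline of the proof}

Let $T_k$ and $U_k$ be the Chebyshev polynomials of the first and second kind. For $0\le\ell<\ell_0$ set
\begin{equation}\label{mk}
t_\ell=\frac{\ell\sqrt b}{1+b},\qquad m_k=\sqrt{\frac2k}\,\kappa^{k/2}\Big(T_k(t_\ell)-b^{-k/2}\Re\zeta(\ell)^k\Big),\qquad \sigma^2=\sum_{k\ge1}m_k^2 .
\end{equation}
Lemma \ref{theta} shows that $t_\ell<1$. Hence $\sigma$ is finite, and it vanishes if and only if $\kappa=0$.

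\begin{theorem}\label{main}
Let $\ell\in[0,\ell_0)$, $\ell\ne2$, and $W_n=\Cr_n(\ell)/\E[\Cr_n(\ell)]$. Let $\eta$ be a standard Gaussian. As $n\to\infty$,
\[
W_n\stackrel{law}{\to}\exp\big(\sigma\eta-\sigma^2/2\big),\qquad \Var(W_n)\to e^{\sigma^2}-1 .
\]
The same holds for $W_n=\Cr_n/\E[\Cr_n]$ with $\ell=0$, in which case
\[
e^{\sigma^2}=\frac{(1-\kappa^2/b)^2}{(1-\kappa^2)(1-\kappa^2/b^2)} .
\]
\end{theorem}

In particular $W_n\to1$ in $L^2$ for every mixture with $\gamma_2=0$. For pure models this removes the condition $p\ge32$ of \cite{SZ} at all energies other than the threshold $\ell=2$.

For $\alpha\in[0,1/2]$, let $\mathcal M_n(\alpha)$ be the number of critical points whose Hessian has at most $\alpha n$ positive eigenvalues. Define $\ell_\alpha\in[0,2]$ by $\semi([\ell_\alpha,2])=\alpha$.

\begin{theorem}\label{quenched}
In probability,
\[
\frac1n\log\Cr_n\to\frac12\log b,\qquad \frac1n\log\mathcal M_n(\alpha)\to\Theta(\ell_\alpha)=\frac12\log b-\frac{b-1}{b+1}\,\frac{\ell_\alpha^2}{4}.
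\]
The case $\alpha=0$ gives the number of local maxima.
\end{theorem}

We do not treat external fields, or constraints on the energy in mixed models.

\medskip

Let $J=(g_{ij}+g_{ji})_{i,j\le N}/\sqrt2$ be the GOE matrix of the quadratic term, and let $\overline W_n=\E[W_n\mid J]$. The first step of the proof (Proposition \ref{dominance}) shows that the chaotic projections $\overline W_n[q]$ satisfy
\begin{equation}\label{tail}
\limsup_{n\to\infty}\Big\|W_n-\sum_{q\le Q}\overline W_n[q]\Big\|_2^2\le\frac CQ .
\end{equation}
We obtain this by comparing two Kac--Rice integrals, without evaluating either. In the second step, rotation invariance forces $\overline W_n[q]$ to be a polynomial in the traces of $J$, and a first moment computation finds its coefficients. The resulting polynomials sum to an exponential. This conclusion parallels the small subgraph conditioning method \cite{Ja} and the cycle expansion of \cite{ALR}.

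Both steps need control of the absolute determinant of the Hessian. When $\kappa>0$, the Hessians at orthogonal points stay correlated. When $\ell<2$, moreover, the ratio of the $L^2$ and $L^1$ norms of the determinant diverges. Proposition \ref{noise} shows that any fixed amount of noise makes this ratio bounded. Its proof uses eigenvalue interlacing to couple the determinant-biased ensemble with the GOE at bounded distance.

\subsection{Notation}
The constants $c,C>0$ may depend on $\xi$, $\ell$ and other fixed parameters, but never on $n$, which is assumed large. A quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$. We write $\hat y=y/\sqrt n$ for numbers and matrices, $M-y$ for $M-yI$, and $\|\cdot\|_p$ for the norm of $L^p(\Pb)$. The monic Hermite polynomials are $\He_j$, and $\boldsymbol\eta=(\eta_k)_{k\ge1}$ is a sequence of independent standard Gaussians. Throughout, $\mathcal K$ is an arbitrary compact subset of $\R\setminus\{\pm2\}$.

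\section{GOE spectra: traces, gaps and determinants}

\subsection{Known properties}
The GOE matrix $M_n$ is the standard Gaussian vector in the space of real symmetric $n\times n$ matrices with scalar product $\frac12\tr MM'$. Its spectrum has density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|\prod_ie^{-\lambda_i^2/4}$. We use the following results.

\begin{itemize}
\item[(G1)] \cite{Jo} Let $h_k(x)=\sqrt{2/k}\,T_k(x/2)$ and $X_k=\tr h_k(\hat M_n)-\E\tr h_k(\hat M_n)$. Then $X=(X_k)_{k\ge1}$ converges to $\boldsymbol\eta$ in finite-dimensional laws. By hypercontractivity, all joint moments converge too.
\item[(G2)] \cite{FFG} The mean eigenvalue density $R_n$, of total mass $n$, satisfies $n^{-1/2}R_n(x\sqrt n)\to\frac1{2\pi}\sqrt{4-x^2}$ locally uniformly on $(-2,2)$.
\item[(G3)] \cite{EYY} Outside an event of negligible probability, for all $i$ the $i$-th eigenvalue is within $n^{-1/7}$ of $\sqrt n$ times the $i/n$-quantile of $\semi$.
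\item[(G4)] \cite{FR} In the union of independent spectra of $M_n$ and $M_{n+1}$, the points of even rank form a GUE spectrum of size $n$, with weight $e^{-\lambda^2/2}$. The number $\mathcal N(I)$ of these points in an interval $I$ is distributed as a sum of independent Bernoulli variables \cite{AGZ}, and $|\E\mathcal N(I)-n\,\semi(I/\sqrt n)|\le C$ \cite{GT}.
\item[(G5)] \cite{D} We have $\E[\det(y-M_n)^4]=\E\prod_{j=1}^4(y+it_j)^n$, where $t\in\R^4$ has density proportional to $\prod_{j<k}(t_j-t_k)^4e^{-|t|^2/2}$.
\end{itemize}

Let $\Lambda=\{\lambda_1<\dots<\lambda_{n+1}\}$ be the spectrum of $M_{n+1}$. Comparing the eigenvalue densities in sizes $n$ and $n+1$, as in \cite{F,ABC}, gives for all measurable $\Psi\ge0$
\begin{equation}\label{removal}
\int_\R\E\big[|\det(M_n-y)|\,\Psi(y,\spec M_n)\big]e^{-y^2/4}dy=K_n\,\E\sum_{\lambda\in\Lambda}\Psi(\lambda,\Lambda\setminus\{\lambda\}),
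\end{equation}
where $K_n=2^{n/2+1}\Gamma(\frac{n+1}2)\asymp(n/e)^{n/2}$. We set
\[
Z_n(y)=\E|\det(M_n-y)|=K_ne^{y^2/4}R_{n+1}(y),\qquad f_{n,y}(M)=\frac{|\det(M-y)|}{Z_n(y)} .
\]

\subsection{Two estimates}

\begin{lemma}\label{gaps}
Let $G(\Lambda)^2=\sum_{i\le n}(\lambda_{i+1}-\lambda_i)^2$. There is a constant $G_0$ such that $\Pb(G(\Lambda)>G_0)$ is negligible.
\end{lemma}

\begin{lemma}\label{dets}
{\rm(i)} For $y\in\R$ and $m\in\{n-1,n\}$, $\ \|\det(M_m-y)\|_4\le n^C\sqrt{n!}\,e^{n\phi(\hat y)}$.

{\rm(ii)} For $\hat y\in\mathcal K$, $\ Z_n(y)\ge n^{-C}\sqrt{n!}\,e^{n\phi(\hat y)}$ and $Z_{n-1}(y)\le Cn^{-1/2}Z_n(y)$.

{\rm(iii)} If $\hat y\to\ell\ne\pm2$ and $u\in\R$, then $Z_n(y+u/\sqrt n)/Z_n(y)\to e^{u\phi'(\ell)}$.

{\rm(iv)} For $\hat y\in\mathcal K$ with $|\hat y|>2$, $\ \|f_{n,y}\|_2\le C$.
\end{lemma}

Both lemmas are proved in Appendix \ref{appA}.

\section{Chaotic expansion of the Hessian determinant}

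\subsection{Wiener chaos and noise}
We refer to \cite{NP} for background. A square integrable function $F$ of a standard Gaussian vector is the orthogonal sum of its chaotic projections $F[q]$. The sum $\sum_{q\le Q}F[q]$ is its projection on polynomials of degree at most $Q$. On such polynomials, scalar or vector-valued, the $L^p$ norms with $1\le p<\infty$ are equivalent, with constants independent of the dimension.

For $0\le\theta<1$ the noise operator is
\[
P_\theta F(x)=\E F\big(\theta x+\sqrt{1-\theta^2}\,g\big)=\sum_q\theta^qF[q](x),
\]
with $g$ standard Gaussian. A polynomial $\Phi$ of degree at most $q$ satisfies
\begin{equation}\label{test}
|\E[F\Phi]|\le2^q\,\|P_{1/2}F\|_2\,\|\Phi\|_2 .
\end{equation}
Translating $g$ and applying Cauchy--Schwarz gives the Harnack inequality of Wang \cite{W}:
\begin{equation}\label{harnack}
P_\theta F(x')\le\exp\Big(\frac{\theta^2|x-x'|^2}{2(1-\theta^2)}\Big)\big(P_\theta(F^2)(x)\big)^{1/2}.
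\end{equation}

\subsection{Invariant functionals}
A function of $M_n$ is \emph{invariant} if it depends only on the spectrum. We say that a sequence of invariant functions $F_n\in L^2$ \emph{has shift} $\mu=(\mu_k)_{k\ge1}$ if $\E[F_n\Phi(X)]\to\E\Phi(\boldsymbol\eta+\mu)$ for every polynomial $\Phi$. The \emph{weight} of a finitely supported multi-index $\mathbf j$ is $|\mathbf j|=\sum_kkj_k$. Put
\[
\He_{\mathbf j}(x)=\prod_k\He_{j_k}(x_k),\qquad \mathcal P_q(\mu;x)=\sum_{|\mathbf j|=q}\frac{\mu^{\mathbf j}}{\mathbf j!}\,\He_{\mathbf j}(x).
\]

\begin{lemma}\label{invariant}
We have $\|X_k-X_k[k]\|_2\to0$. If $F_n$ has shift $\mu$, then $\|F_n[q]-\mathcal P_q(\mu;X)\|_2\to0$ for each $q$, and $P_\theta F_n$ has shift $(\theta^k\mu_k)_k$.
\end{lemma}

\begin{proof}
Chaotic projections commute with orthogonal conjugation. The invariant polynomials of degree at most $q$ are spanned by products of traces of powers, hence by the $\He_{\mathbf j}(X)$ with $|\mathbf j|\le q$. By (G1), the Gram matrix of this finite family tends to the diagonal matrix with entries $\mathbf j!$.

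Since $\E[X_k\He_{\mathbf j}(X)]\to0$ for $|\mathbf j|<k$, the first claim follows. Since $\E[F_n\He_{\mathbf j}(X)]\to\mu^{\mathbf j}$, the projection of $F_n$ on degree at most $q$ is $\sum_{i\le q}\mathcal P_i(\mu;X)+o(1)$ in $L^2$. Taking differences gives the second claim. Finally,
\[
\E[P_\theta F_n\,\He_{\mathbf j}(X)]=\sum_{q\le|\mathbf j|}\theta^q\,\E[F_n[q]\He_{\mathbf j}(X)]\to\theta^{|\mathbf j|}\mu^{\mathbf j}.\qedhere
\]
\end{proof}

\subsection{The projections of the absolute determinant}

\begin{proposition}\label{noise}
For each $\theta<1$, $\|P_\theta f_{n,y}\|_2\le C$ uniformly for $\hat y\in\mathcal K$.
\end{proposition}

\begin{proof}
By Lemma \ref{dets}(iv) we may assume $|\hat y|<2$. Put $h=P_\theta f_{n,y}$ and $\Phi=P_\theta h$. These functions are invariant and non-negative, $\|h\|_2^2=\E[f_{n,y}\Phi]$, and $\|\Phi\|_4\le\|f_{n,y}\|_4\le n^C$.

Let $\delta$ be uniform on $[0,n^{-1/2}]$ and independent of $M=M_n$. Translating $M$ by $\delta I$ gives
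\[
\|h\|_2^2=\E\big[\tilde f\,L\,\Phi(M-\delta)\big],\qquad \tilde f=\frac{|\det(M-y-\delta)|}{Z_n(y)},\quad L=e^{\delta\tr M/2-n\delta^2/4}.
\]
Let $I=[y,y+n^{-1/2}]$. By (G2), $Z_n(y)\asymp K_n\sqrt n\,e^{u^2/4}$ for $u\in I$. Therefore \eqref{removal} implies
\begin{equation}\label{palm}
\E\big[\tilde f\,\Psi(y+\delta,\spec M)\big]\le C\,\E\sum_{\lambda\in\Lambda\cap I}\Psi(\lambda,\Lambda\setminus\{\lambda\}).
\end{equation}

Let $\mathcal B$ be the event $G(\spec M\cup\{y+\delta\})>G_0$. By \eqref{palm} and Lemma \ref{gaps}, $\|\tilde f1_{\mathcal B}\|_1$ is negligible. By Lemma \ref{dets}, so is $\|\tilde f1_{\mathcal B}\|_2\le\|\tilde f1_{\mathcal B}\|_1^{1/3}\|\tilde f\|_4^{2/3}$. Also
\[
\|L\,\Phi(M-\delta)\|_2^4\le\E[L^3]\,\E[L\,\Phi(M-\delta)^4]\le C\|\Phi\|_4^4\le n^C.
\]
Hence $\mathcal B$ contributes $o(1)$ to $\|h\|_2^2$.

On the complement of $\mathcal B$ we apply \eqref{palm}. Let $M'$ be the principal $n\times n$ submatrix of $M_{n+1}$; it is a GOE matrix. Its $j$-th eigenvalue lies in $[\lambda_j,\lambda_{j+1}]$, and so does the $j$-th point of $\Lambda\setminus\{\lambda\}$. If $G(\Lambda)\le G_0$ and $\lambda\in I$, the ordered vectors $\spec M'$ and $(\Lambda\setminus\{\lambda\})-(\lambda-y)$ are thus at Euclidean distance at most $G_0+1$. We use \eqref{harnack} for the corresponding diagonal matrices and obtain
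\[
\|h\|_2^2\le C\,\E\Big[\,|\Lambda\cap I|\;e^{|\tr M_{n+1}|/(2\sqrt n)}\,\big(P_\theta(h^2)(M')\big)^{1/2}\Big]+o(1).
\]
By (G4), $|\Lambda\cap I|\le2\mathcal N(I)+1$ has bounded moments. The exponential has bounded moments as well, and the last factor has $L^2$ norm $\|h\|_2$. Thus $\|h\|_2^2\le C\|h\|_2+o(1)$.
\end{proof}

\begin{proposition}\label{shift}
If $\hat y\to\ell\ne\pm2$, then $f_{n,y}$ has shift $\mu_k=-\sqrt{2/k}\,\Re\zeta(\ell)^k$.
\end{proposition}

\begin{proof}
Write $f=f_{n,y}$. Since $X_1=\tr M/\sqrt{2n}$, translation and Lemma \ref{dets}(iii) give
\[
\E[fe^{uX_1}]=e^{u^2/2}\,Z_n\big(y-u\sqrt{2/n}\big)/Z_n(y)\to e^{u^2/2+u\mu_1}.
\]
This settles polynomials in $X_1$.

For $k\ge2$ let $S=X_k-\sqrt k\,U_{k-1}(\hat y/2)X_1$. As $h_k'(x)=\sqrt{k/2}\,U_{k-1}(x/2)$, we have $\nabla S=2n^{-1/2}(h_k'(\hat M)-h_k'(\hat y))$, and so
\[
\langle\nabla f,\nabla S\rangle=f\cdot\frac2n\tr\frac{h_k'(\hat M)-h_k'(\hat y)}{\hat M-\hat y}.
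\]
The factor multiplying $f$ is a polynomial. It converges in $L^2$ to
\[
2\int\frac{h_k'(x)-h_k'(\ell)}{x-\ell}\,d\semi(x)=\sqrt{2k}\,U_{k-2},
\]
where from now on $U_j=U_j(\ell/2)$. Similarly $\langle\nabla X_j,\nabla X_k\rangle=\frac2n\tr (h_j'h_k')(\hat M)\to k\delta_{jk}$. Let $\mathcal L$ multiply the $q$-th chaos by $q$; Lemma \ref{invariant} gives $\mathcal LX_k-kX_k\to0$ in $L^2$.

We insert these limits in the integration by parts formula $\E[f\Phi(X)\mathcal LS]=\E\langle\nabla(f\Phi(X)),\nabla S\rangle$. The errors are polynomials of bounded degree tending to $0$ in $L^2$. By \eqref{test} and Proposition \ref{noise}, their integrals against $f$ tend to $0$. Hence
\[
\E\Big[f\,\Phi\,\big(kX_k-\sqrt k\,U_{k-1}X_1-\sqrt{2k}\,U_{k-2}\big)\Big]=\E\Big[f\,\big(k\,\partial_k\Phi-\sqrt k\,U_{k-1}\partial_1\Phi\big)\Big]+o(1).
\]
This expresses the moment of any monomial containing $X_k$ through moments of lower weight. The vector $\boldsymbol\eta+\mu$ obeys the same relations exactly, because $\zeta^k=\zeta U_{k-1}-U_{k-2}$ implies $k\mu_k-\sqrt k\,U_{k-1}\mu_1=\sqrt{2k}\,U_{k-2}$. Induction on the weight ends the proof.
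\end{proof}

\subsection{Bordered determinants}
Conditioning on a second critical point changes one row and column of the Hessian. For a symmetric matrix $A$ of size $n-1$ and $z\in\R^{n-1}$, put $B_y=z^{\mathsf T}\adj(A-y)z$ and
\[
F_y(A,z)=\frac{|d\sqrt n\det(A-y)-\omega^2B_y|}{Z_n(y)},\qquad E_y(A,z)=\frac{\sqrt n\,|\det(A-y)|+|B_y|}{Z_n(y)} .
\]
The numerator of $F_y$ is the absolute determinant of $A-y$ bordered by the vector $\omega z$ and the corner entry $d\sqrt n$.

Let $A_1,A_2$ be GOE matrices of size $n-1$ with entrywise correlation $\varrho$. Independently, let $z_1,z_2$ be standard Gaussian vectors with coordinatewise correlation $\tau$. Let $\mathcal D_n(\varrho,d,\omega;y_1,y_2)$ be the value of $\E[F_{y_1}(A_1,z_1)F_{y_2}(A_2,z_2)]$ when $\tau=0$.

\begin{lemma}\label{border}
The following hold uniformly for $\hat y_1,\hat y_2\in\mathcal K$, $|\varrho|\le\varrho_0<1$, $|\tau|\le1$ and bounded $d,\omega$.

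{\rm(i)} $\E[E_{y_1}(A_1,z_1)E_{y_2}(A_2,z_2)]\le C$.

{\rm(ii)} $\mathcal D_n$ is bounded by $C$ and is $C$-Lipschitz in $(\varrho,d,\omega)$.

{\rm(iii)} $\E[F_{y_1}(A_1,z_1)F_{y_2}(A_2,z_2)]=\mathcal D_n(\varrho,d,\omega;y_1,y_2)+o(1)$.
\end{lemma}

The proof is in Appendix \ref{appB}.

\section{Proof of Theorems \ref{main} and \ref{quenched}}

Fix $\ell$ as in Theorem \ref{main}. Let $I_n=[\ell\sqrt N,\infty)$; for the total count take $\ell=0$ and $I_n=\R$. Write $\Cr$ for the number of critical points with $Y\in I_n$. We use the weighted Kac--Rice formula \cite[Theorems 6.2 and 6.4, Proposition 6.5]{AW}, which holds for smooth Gaussian fields whose value at each point is non-degenerate.

\subsection{The first moment}

\begin{lemma}\label{theta}
We have $t_\ell<1$. For all $y\ge\ell$ and $u\ge v$,
\[
\Theta(y)\le\Theta(\ell)-c(y-\ell)^2,\qquad \Theta_u(y)\le\Theta(\ell)-c\min(u-v,1).
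\]
\end{lemma}

\begin{proof}
For $y\ge0$ we have $\Theta_u'(y)\le-y(1/u-1/2)$. This gives the first inequality, and shows that $\Theta_u(y)\le\Theta_u(\ell)$ when $u\le2$. For $u\ge2$, \eqref{phi} gives $\Theta_u(y)\le0<\Theta(\ell)$. It remains to study $\Theta_u(\ell)$ for $u\in[v,2]$. There
\[
\partial_u\Theta_u(\ell)=\frac1{2(u-1)}\Big(\frac{\ell^2(u-1)}{u^2}-1\Big),
\]
and the bracket is non-decreasing, with value $t_\ell^2-1$ at $u=v$. Since $\Theta_2(\ell)<\Theta_v(\ell)$, this value is negative, and $\Theta_u(\ell)<\Theta_v(\ell)$ on $(v,2]$. The quotient $(\Theta_v(\ell)-\Theta_u(\ell))/(u-v)$ is therefore bounded below by a positive constant.
\end{proof}

Let $\varphi_v$ be the centred Gaussian density of variance $v$, and set
\[
\mathcal Z_n=\int_{I_n}Z_n(y)\varphi_v(y)\,dy,\qquad \pi_n(dy)=\mathcal Z_n^{-1}Z_n(y)\varphi_v(y)1_{I_n}(y)\,dy .
\]
Kac--Rice and Lemmas \ref{dets} and \ref{theta} give
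\begin{equation}\label{first}
\mathcal Z_n=n^{O(1)}\sqrt{n!}\;b^{-n/2}e^{n\Theta(\ell)},\qquad \E[\Cr]=|\mathcal S^n|\Big(\frac b{2\pi}\Big)^{n/2}\mathcal Z_n=n^{O(1)}e^{n\Theta(\ell)} .
\end{equation}
They also show that $\pi_n(I_n')\to1$, where $I_n'=\{y\in I_n:|y-\ell\sqrt n|\le\log n\}$.

\subsection{The two-point function}
For $0\le\theta<1$, let $H^\theta$ be a copy of $H$ whose quadratic coefficients have correlation $\theta$ with those of $H$, and whose other coefficients are independent of $H$. Below, $H'$ is either $H$ or $H^\theta$. The cross-covariance of $H$ and $H'$ is given by $\tilde\xi=\xi$ or by $\tilde\xi(r)=\theta\gamma_2^2r^2$, so that $\tk=\tilde\xi''(0)$ equals $\kappa$ or $\theta\kappa$. For $r=\langle x,x'\rangle\in(-1,1)$ set
\[
s=\sqrt{1-r^2},\quad a=\tilde\xi'(r),\quad w=\tilde\xi''(r),\quad \chi=\frac{1-a^2}{s^2},\quad D_\pm=1\pm(s^2w-ra).
\]

\begin{lemma}\label{cov}
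The spherical gradients of $H$ at $x$ and of $H'$ at $x'$ have a joint density, equal to $(2\pi)^{-n}(1-a^2)^{-(n-1)/2}(D_+D_-)^{-1/2}$ at zero. Given that both vanish, the two Hessians divided by $\sqrt b$ are distributed as
\[
\mathcal H_j=\begin{pmatrix}A_j-Y_j&\omega_rz_j\\ \omega_rz_j^{\mathsf T}&d_j\end{pmatrix},\qquad \omega_r^2=1-\frac{w^2}{b\chi},\qquad j=1,2 .
\]
Here $A_j,z_j$ are as in Lemma \ref{border}, with $\varrho=w/b$ and some $\tau$. The $Y_j$ are the normalised radial derivatives, and $(Y_1,Y_2,d_1,d_2)$ is a centred Gaussian vector independent of the $A_j,z_j$. The variables $(Y_1\pm Y_2)/\sqrt2$ are independent, with variances
\begin{equation}\label{vpm}
v_\pm=v\pm\frac{r(a+rw)}b-\frac{s^2(a+rw)^2}{bD_\pm}>0 .
\end{equation}
Given also $(Y_1,Y_2)=y$, the entry $d_1$ has bounded variance and mean $\frac{2\tk}{b+1}y_2-y_1+O(|r||y|)$ as $r\to0$; symmetrically for $d_2$.
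\end{lemma}

\begin{lemma}\label{ineq}
Let $H'=H$, $v_r=1+\chi/b$ and $\varpi^2=\omega_r^2+\Var(d_1)$. Then
\[
\chi\ge1+\frac{1-\kappa}2r^2,\qquad \frac2{v_\pm}\ge\frac1v+\frac1{v_r},\qquad \int_{-1}^1\frac{\varpi^2\,dr}{s\sqrt{D_+D_-}}\le C .
\]
\end{lemma}

Both lemmas are proved in Appendix \ref{appC}. Write $\E_r$ for expectation under the law of Lemma \ref{cov}. Consider pairs $x'\ne\pm x$, with $x$ critical for $H$, $x'$ critical for $H'$, and $(r,Y_1,Y_2)$ in a set $\mathcal A$. By Kac--Rice, their mean number divided by $\E[\Cr]^2$ is
\begin{equation}\label{KR}
\frac{|\mathcal S^{n-1}|}{|\mathcal S^n|\,\mathcal Z_n^2}\int_{-1}^1\frac{\chi^{-(n-1)/2}}{s\sqrt{D_+D_-}}\;\E_r\big[|\det\mathcal H_1\det\mathcal H_2|\,1_{\mathcal A}\big]\,dr .
\end{equation}
We call a pair \emph{central} if $|r|\le n^{-1/2}\log n$ and $Y_1,Y_2\in I_n'$.

The next lemma disposes of the other pairs. For $\ell>2$, its content on the exponential scale goes back to Belius and Schmidt \cite{BS}. We give a full proof because we need a strict margin and polynomial errors.

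\begin{lemma}\label{far}
For $H'=H$, the pairs that are not central contribute $o(1)$ to $\E[W_n^2]$.
\end{lemma}

\begin{proof}
Pairs with $x'=\pm x$ contribute at most $2/\E[\Cr]\to0$. For the others, write $(Y_1,Y_2,d_1,d_2)$ as a linear image of a standard Gaussian vector $g\in\R^4$. Then $|d_j|\le\varpi|g|$, and Lemma \ref{ineq} gives
\[
\frac{Y_1^2+Y_2^2}4\Big(\frac1v+\frac1{v_r}\Big)\le\frac{|g|^2}2 .
\]
If $M_n$ has block $A$ and border $z$, averaging over its corner entry gives
\begin{equation}\label{By}
B_y=-\E[\det(M_n-y)\mid A,z]-y\det(A-y).
\end{equation}
By Cauchy--Schwarz, Lemma \ref{dets}(i) and the bound $e^{\phi(y)}\le C(1+|y|)$,
\[
\E_r\big[|\det\mathcal H_1\det\mathcal H_2|\bigm|g\big]\le n^Cn!\;\varpi^2(1+|g|)^4\,e^{(n-1)(\phi(\hat Y_1)+\phi(\hat Y_2))}.
\]
For a non-central pair with $Y_1,Y_2\in I_n$, Lemmas \ref{theta} and \ref{ineq} yield
\begin{align*}
\phi(\hat Y_1)+\phi(\hat Y_2)-\frac12\log\chi&\le-\log b+\frac12\sum_{j=1}^2\big(\Theta(\hat Y_j)+\Theta_{v_r}(\hat Y_j)\big)+\frac{|g|^2}{2n}\\
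&\le-\log b+2\Theta(\ell)-c\,\frac{\log^2n}n+\frac{|g|^2}{2n}.
\end{align*}
Finally $\E[(1+|g|)^4e^{(1-1/n)|g|^2/2}]\le n^C$. By \eqref{first} and the integral bound of Lemma \ref{ineq}, these pairs contribute at most $n^Ce^{-c\log^2n}$ to \eqref{KR}.
\end{proof}

\subsection{Dominance of the low-order chaoses}

\begin{proposition}\label{dominance}
The sequence $W_n$ is bounded in $L^2$, and \eqref{tail} holds.
\end{proposition}

\begin{proof}
We compute \eqref{KR} over central pairs, for both choices of $H'$. As $r\to0$,
\[
\chi=1+(1-\tk^2)r^2+O(|r|^3),\qquad v_+=v+\frac{2\tk(1-\tk)}{b(1+\tk)}r^2+O(|r|^3),
\]
while $v_-=v+O(r^2)$ and $D_+D_-\to1-\tk^2$. Let $p_r$ be the density of $(Y_1,Y_2)$. Uniformly over central pairs,
\[
\chi^{-(n-1)/2}\,\frac{p_r(y_1,y_2)}{\varphi_v(y_1)\varphi_v(y_2)}=(1+o(1))\,e^{-nr^2\beta(\tk)/2},\qquad \beta(\tk)=(1-\tk^2)\Big(1-\frac{4\tk\,t_\ell^2}{(1+\tk)^2}\Big).
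\]
Note that $\beta(\tk)\ge(1-\kappa^2)(1-t_\ell^2)>0$.

Put
\[
\varrho=\frac{\tk}b,\qquad d=\ell\Big(\frac{2\tk}{b+1}-1\Big),\qquad \omega^2=1-\frac{\tk^2}b .
\]
Given $Y_1=y_1$ and $Y_2=y_2$, the variable $|\det\mathcal H_j|/Z_n(y_j)$ differs from $F_{y_j}(A_j,z_j)$ by at most
\[
\big(|\hat d_j-d|+|\omega_r^2-\omega^2|\big)\,E_{y_j}(A_j,z_j).
\]
By Lemma \ref{cov}, the two prefactors tend to $0$ in $L^2$ and are independent of the $A_j,z_j$. Also $w/b\to\varrho<1$. Lemma \ref{border} now gives, uniformly,
\[
\frac{\E_r\big[|\det\mathcal H_1\det\mathcal H_2|\bigm|Y_1=y_1,Y_2=y_2\big]}{Z_n(y_1)Z_n(y_2)}=\mathcal D_n(\varrho,d,\omega;y_1,y_2)+o(1).
\]
Since $|\mathcal S^{n-1}|/|\mathcal S^n|\sim\sqrt{n/2\pi}$, the central pairs contribute $\mathcal I_n(\tk)+o(1)$, where
\[
\mathcal I_n(\tk)=\frac1{\sqrt{(1-\tk^2)\beta(\tk)}}\iint_{I_n'\times I_n'}\mathcal D_n(\varrho,d,\omega;y_1,y_2)\,\pi_n(dy_1)\,\pi_n(dy_2).
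\]
The function $\mathcal I_n$ is the same for both choices of $H'$. By Lemma \ref{border}(ii) it is bounded and Lipschitz on $[0,\kappa]$, uniformly in $n$.

Lemma \ref{far} gives $\E[W_n^2]=\mathcal I_n(\kappa)+o(1)$, which is bounded. For $H'=H^\theta$ we simply discard the non-central pairs:
\[
\sum_q\theta^q\|\overline W_n[q]\|_2^2=\E[W_n(H)W_n(H^\theta)]\ge\mathcal I_n(\theta\kappa)+o(1).
\]
Subtracting,
\[
\|W_n-\overline W_n\|_2^2+\sum_q(1-\theta^q)\|\overline W_n[q]\|_2^2\le C(1-\theta)+o(1),
\]
with $C$ independent of $\theta$. Take $\theta=1-1/Q$, so that $1-\theta^q\ge1-1/e$ for $q>Q$.
\end{proof}

\subsection{Identification of the projections}
By rotation invariance, $\overline W_n$ is an invariant function of the GOE matrix $J$, of size $N$.

\begin{proposition}\label{planted}
The sequence $\overline W_n$ has shift $m=(m_k)$, given by \eqref{mk}.
\end{proposition}

\begin{proof}
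By Kac--Rice, the spectrum of $J$ under $W_n\,d\Pb$ is obtained as follows. Sample $y$ from $\pi_n$, condition a fixed point $x$ to be critical with $Y(x)=y$, and weight by $f_{n,y}(M_n)$. It suffices to treat an arbitrary sequence $y\in I_n'$.

The quadratic term of $H$ is $\frac12\sqrt\kappa\,\langle x,Jx\rangle$. The block $J_0$ of $J$ on $x^\perp$ therefore has correlation $\sqrt{\kappa/b}$ with $M_n$. The border has correlation $\sqrt\kappa$ with the gradient, and the corner entry has covariance $2\sqrt{\kappa/b}$ with $Y$. These three pairs are independent. After conditioning and weighting,
\[
J=\begin{pmatrix}J_0&\sqrt{1-\kappa}\,z\\ \sqrt{1-\kappa}\,z^{\mathsf T}&e\end{pmatrix},
\]
with $J_0,z,e$ independent. Here $z$ is standard Gaussian, $\hat e\to2\sqrt\kappa\,t_\ell$ in probability, and $J_0$ has density $P_{\sqrt{\kappa/b}}\,f_{n,y}$ with respect to the GOE. By Proposition \ref{shift} and Lemma \ref{invariant}, jointly in $k$,
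\begin{equation}\label{block}
X_k(J_0)\stackrel{law}{\to}\eta_k-\sqrt{2/k}\,(\kappa/b)^{k/2}\Re\zeta^k .
\end{equation}

As power series in $u$, Schur's formula gives
\[
\frac{\det(1-u\hat J+u^2)}{\det(1-u\hat J_0+u^2)}=1-u\hat e+u^2-u^2\,\frac{1-\kappa}n\,z^{\mathsf T}(1-u\hat J_0+u^2)^{-1}z .
\]
By \eqref{block}, the spectral moments of $\hat J_0$ tend to those of $\semi$, and $\int(1-ux+u^2)^{-1}d\semi(x)=1$. So the right side converges in probability, coefficient by coefficient, to $1-2\sqrt\kappa\,t_\ell u+\kappa u^2$. Taking logarithms and using $\log(1-2xu+u^2)=-2\sum_kT_k(x)u^k/k$, we find
\[
\tr T_k(\hat J/2)-\tr T_k(\hat J_0/2)\to\kappa^{k/2}T_k(t_\ell).
\]

The definition of $X_k(J)$ uses $\sqrt N$ in place of $\sqrt n$. This adds to the limit a constant depending only on $k$ and $\semi$. For an unconditioned GOE matrix the same computation applies with $\kappa=0$, and the convergence holds in $L^1$. That constant is therefore cancelled by the centrings, and
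\[
X_k(J)-X_k(J_0)\to\sqrt{2/k}\,\kappa^{k/2}T_k(t_\ell)\quad\text{in probability}.
\]
Together with \eqref{block}, this shows that $X(J)$ converges in law to $\boldsymbol\eta+m$ under $W_n\,d\Pb$. Moments converge too, since $\E[W_n\Phi(X)^2]\le\|W_n\|_2\|\Phi(X)\|_4^2\le C$ for every polynomial $\Phi$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{planted}, Lemma \ref{invariant} and (G1),
\[
\sum_{q\le Q}\overline W_n[q]\stackrel{law}{\to}\sum_{q\le Q}\mathcal P_q(m;\boldsymbol\eta),
\]
with convergence of second moments. As $Q\to\infty$, the right side tends in $L^2$ to $\exp(\sum_km_k\eta_k-\sigma^2/2)$, by the generating function of the Hermite polynomials. The theorem now follows from \eqref{tail}. For $\ell=0$ the odd $m_k$ vanish and $m_{2j}^2=\kappa^{2j}(1-b^{-j})^2/j$, which sums to the stated value. \qed

\subsection{Proof of Theorem \ref{quenched}}
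The limit in Theorem \ref{main} is almost surely positive. With \eqref{first}, this gives $\frac1n\log\Cr_n\to\Theta(0)$ and $\frac1n\log\Cr_n(\ell)\to\Theta(\ell)$ in probability.

Take $\ell\in(\ell_\alpha,\ell_0)$, $\ell\ne2$. At a point counted by $\Cr_n(\ell)$ but not by $\mathcal M_n(\alpha)$, the matrix $M_n$ has more than $\alpha n$ eigenvalues above $\ell\sqrt n$. This has negligible probability by (G3). By Kac--Rice, Cauchy--Schwarz and Lemma \ref{dets}(i), the mean number of such points is $o(\E[\Cr_n(\ell)])$. Hence $\frac1n\log\mathcal M_n(\alpha)\ge\Theta(\ell)-o(1)$ in probability, and we let $\ell\downarrow\ell_\alpha$.

For $\alpha=1/2$ the upper bound follows from $\mathcal M_n(\alpha)\le\Cr_n$. Otherwise take $0\le\ell<\ell_\alpha$. At a point counted by $\mathcal M_n(\alpha)$ but not by $\Cr_n(\ell)$, the matrix $M_n$ has at most $\alpha n$ eigenvalues above $\ell\sqrt N$. For a suitable Lipschitz $h$, this forces $\tr h(\hat M_n)$ to deviate from its mean by $cn$. By Gaussian concentration the probability is at most $e^{-cn^2}$, so the mean number of such points is at most $e^{Cn-cn^2}$. Thus $\mathcal M_n(\alpha)\le\Cr_n(\ell)$ with probability tending to one, and we let $\ell\uparrow\ell_\alpha$. \qed

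\appendix

\section{GOE estimates: proofs of Lemmas \ref{gaps} and \ref{dets}}\label{appA}

\begin{proof}[Proof of Lemma \ref{gaps}]
If $\Lambda$ misses an interval $I$, then by interlacing the principal submatrix has at most one eigenvalue in $I$. Hence (G4) gives
\[
\Pb(\Lambda\cap I=\emptyset)^2\le\Pb(\mathcal N(I)\le1)\le e\,\E[e^{-\mathcal N(I)}]\le Ce^{-cn\,\semi(I/\sqrt n)} .
\]
If $I$ has endpoints $x,x'\in[-2\sqrt n,2\sqrt n]$, concavity of the semicircle density gives $n\,\semi(I/\sqrt n)\ge c|x-x'|\sqrt{4n-x^2}$. Let $l_i$ be the length of $(\lambda_i,\lambda_{i+1})\cap[-2\sqrt n,2\sqrt n]$. Then
\[
\E\sum_il_i^2\le C\int_{-2\sqrt n}^{2\sqrt n}\int_\R e^{-c|x-x'|\sqrt{4n-x^2}}\,dx'dx\le C\int_{-2\sqrt n}^{2\sqrt n}\frac{dx}{\sqrt{4n-x^2}}\le C .
\]

Let $\mathcal R$ be the set of ordered spectra contained in $[-2\sqrt n-1,2\sqrt n+1]$ with all gaps at most $n^{-1/8}$. It is convex, and its complement has negligible probability by (G3). On $\mathcal R$ we have $G\le(\sum l_i^2)^{1/2}+2$, so $\E[G\mid\mathcal R]\le C$.

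On $\mathcal R$, the Hessian of $\sum_i\lambda_i^2/4-\sum_{i<j}\log(\lambda_j-\lambda_i)$ dominates the quadratic form
\[
\|x\|_*^2=\frac12|x|^2+n^{1/4}\sum_i(x_{i+1}-x_i)^2,
\]
and $G$ is $n^{-1/8}$-Lipschitz for $\|\cdot\|_*$. Concentration for uniformly log-concave measures on convex sets \cite{BL} yields
\[
\Pb\big(G>\E[G\mid\mathcal R]+1\bigm|\mathcal R\big)\le e^{-n^{1/4}/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{dets}]
Expand the Vandermonde factor in (G5) in Hermite polynomials. For a standard Gaussian $t$,
\[
\E[\He_j(t)(y+it)^m]=i^j\frac{m!}{(m-j)!}\,\He_{m-j}(y).
\]
Hence $\|\det(M_m-y)\|_4\le n^C\max_{j\le n}|\He_j(y)|$. Mehler's formula reads
\[
\sum_j\He_j(y)^2\frac{x^j}{j!}=(1-x^2)^{-1/2}e^{y^2x/(1+x)} .
\]
For $u\ge2$ take $1/x=(u-1)(1+1/n)$. This gives $\He_j(y)^2\le C\sqrt n\,n!\,(u-1)^ne^{y^2/u}$ for $j\le n$, and (i) follows from \eqref{phi}.

We claim that, for $\hat y\in\mathcal K$,
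\begin{equation}\label{Zn}
Z_n(y)\asymp n^{\iota/2}(n/e)^{n/2}e^{n\phi(\hat y)},\qquad \iota=1_{\{|\hat y|<2\}} .
\end{equation}
This implies (ii), because $n\phi(y/\sqrt n)$ has bounded derivative in $n$. For $|\hat y|<2$, both \eqref{Zn} and (iii) follow from $Z_n(y)=K_ne^{y^2/4}R_{n+1}(y)$ and (G2).

By symmetry it remains to treat $\hat y\ge2+2\varepsilon$. Let $h(x)=\log(\hat y-x)$ on $[-2-\varepsilon,2+\varepsilon]$, extended continuously by constants, and let $S=\tr h(\hat M_n)$. By (G4) and interlacing, the mean number of eigenvalues of $M_n$ in any interval $I$ is $n\,\semi(I/\sqrt n)+O(1)$. Thus $\E S=n(\phi(\hat y)-\frac12)+O(1)$. As $S$ is a $C$-Lipschitz function of $M_n$, we get $\|e^S\|_p\asymp e^{\E S}$ for $1\le p\le4$.

We have $|\det(M_n-y)|=n^{n/2}e^S$ unless the operator norm of $\hat M_n$ exceeds $2+\varepsilon$, which has probability at most $e^{-cn}$. By (i), the difference has $L^2$ norm at most $e^{-cn}n^{n/2}e^{\E S}$. This proves \eqref{Zn} and (iv). Replacing $y$ by $y+u/\sqrt n$ changes $S$ by a bounded amount, which tends in probability to $u\phi'(\ell)$. This proves (iii).
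\end{proof}

\section{Bordered determinants: proof of Lemma \ref{border}}\label{appB}

By \eqref{By} and Lemma \ref{dets}(ii), $E_y\le\E[f_{n,y}\mid A,z]+Cf_{n-1,y}(A)$. Proposition \ref{noise} therefore gives
\begin{equation}\label{PE}
\|P_\theta E_y\|_2\le C\qquad\text{for each }\theta<1 .
\end{equation}
Let a bar denote the average over $z$. Since $0\le F_y\le CE_y$, the same bound holds for $\bar E_y$ and $\bar F_y$. For fixed $A$, the function $F_y$ is the absolute value of a quadratic polynomial in $z$, and $E_y$ is a sum of two such functions. With $\mathbf V=\nabla_zF_y$, equivalence of norms gives
\begin{equation}\label{inz}
\|E_y(A,\cdot)\|_2+\|\mathbf V(A,\cdot)\|_2\le C\bar E_y(A).
\end{equation}

Thus the expectation in (i) is at most $C\E[\bar E_{y_1}(A_1)\bar E_{y_2}(A_2)]$. This is bounded by \eqref{PE} with $\theta^2=\varrho_0$. Next, $\mathcal D_n=\sum_i\varrho^i\,\E[\bar F_{y_1}[i]\bar F_{y_2}[i]]$. By \eqref{PE} with $\theta^2>\varrho_0$, this series and its derivative in $\varrho$ are bounded. The Lipschitz bound in $(d,\omega)$ follows from (i). This proves (ii).

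For (iii), let $F_{ij}$ be the component of $F_y$ of chaotic order $i$ in $A$ and $j$ in $z$. By Cauchy--Schwarz it suffices to show that, uniformly,
\[
\sum_{i\ge0,\,j\ge1}\varrho_0^i\,\|F_{ij}\|_2^2\to0 .
\]
Take $A_1,A_2$ with correlation $\varrho_1\in(\varrho_0,1)$. By \eqref{inz} and \eqref{PE},
\[
\sum_{i,j}j\,\varrho_1^i\,\|F_{ij}\|_2^2=\E\langle\mathbf V(A_1,z),\mathbf V(A_2,z)\rangle\le C .
\]
So the terms with large $i$ or $j$ are uniformly small. It remains to prove, for fixed $q$, that the projection $\mathbf U$ of $\mathbf V$ on polynomials of degree at most $q$ tends to $0$ in $L^2$.

The polynomial $\mathbf U$ satisfies $\mathbf U(OAO^{\mathsf T},Oz)=O\,\mathbf U(A,z)$ for orthogonal $O$. By the first fundamental theorem of invariant theory \cite{P},
\[
\mathbf U=n^{-1/2}\sum_{k<q}p_k(A,z)\,\hat A^kz
\]
with scalar polynomials $p_k$. Let $\mathcal G$ be the event that $|z^{\mathsf T}\hat A^kz/n-\int x^kd\semi|\le\varepsilon$ for all $k\le2q$. These differences are polynomials of bounded degree with $L^2$ norm $O(n^{-1/2})$, so $\Pb(\mathcal G^c)$ is negligible. The moment matrix of $\semi$ is positive definite. Hence, if $\varepsilon$ is a small constant, $|p_k|\le C|\mathbf U|$ on $\mathcal G$.

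Now $\mathbf V=\pm2\omega^2\adj(A-y)z/Z_n(y)$, and
\[
\adj(A-y)\hat A^k=\hat y^k\adj(A-y)+n^{-1/2}\det(A-y)\sum_{j<k}\hat y^{k-1-j}\hat A^j .
\]
Therefore $|\langle\mathbf V,\hat A^kz\rangle|\le CE_y$ on $\mathcal G$, and
\[
\|\mathbf U\|_2^2=\E\langle\mathbf V,\mathbf U\rangle\le Cn^{-1/2}\,\E[E_y|\mathbf U|]+\|\mathbf V\|_2\|\mathbf U\|_4\,\Pb(\mathcal G^c)^{1/4}.
\]
By \eqref{test} and \eqref{PE}, $\E[E_y|\mathbf U|]^2\le\E[E_y]\,\E[E_y|\mathbf U|^2]\le C\|\mathbf U\|_4^2$. Moreover $\|\mathbf U\|_4\le C\|\mathbf U\|_2$, and $\|\mathbf V\|_2\le n^C$ by \eqref{inz} and Lemma \ref{dets}. We conclude that $\|\mathbf U\|_2\le Cn^{-1/2}$. \qed

\section{Covariance matrices: proofs of Lemmas \ref{cov} and \ref{ineq}}\label{appC}

\begin{proof}[Proof of Lemma \ref{cov}]
This is a variant of the computations in \cite{S1,BSZ}. Let $\Pi$ be the plane spanned by $x$ and $x'$, and let $(e_i)$ be an orthonormal basis of $\Pi^\perp$. Put $\mathbf t_1=(x'-rx)/s$ and $\mathbf t_2=(x-rx')/s$. Euclidean derivatives satisfy
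\[
\Cov\big(\partial_uH(x),\partial_{u'}H'(x')\big)=a\langle u,u'\rangle+w\langle u,x'\rangle\langle u',x\rangle .
\]
At points of $\Pi$, derivatives involving different monomials in the $\partial_{e_i}$ are independent. This splits the derivatives of order at most two into three groups.

\emph{Two directions in $\Pi^\perp$.} These give $\sqrt b\,A_1$ and $\sqrt b\,A_2$, with correlation $w/b$.

\emph{One direction in $\Pi^\perp$.} The pair $\partial_{e_i}H(x),\partial_{e_i}H'(x')$ has unit variances and covariance $a$. The variable $\partial_{e_i}\partial_{\mathbf t_1}H(x)$ has variance $b$, and covariances $0$ and $ws$ with this pair. Its conditional variance is thus $b-w^2/\chi=b\omega_r^2$. The same holds at $x'$, and these vectors are i.i.d.\ in $i$.

\emph{No direction in $\Pi^\perp$.} The law of this group does not depend on $n$. Let $R_j=\sqrt b\,Y_j$, and let $S_j$ be the derivative along $\mathbf t_j$. Then $\Var R_j=1+b$, $\Var S_j=1$, $\Cov(R_j,S_j)=0$, and
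\begin{gather*}
\Cov(R_1,R_2)=r(a+rw),\qquad \Cov(S_1,S_2)=s^2w-ra,\\
\Cov(R_1,S_2)=\Cov(R_2,S_1)=s(a+rw).
\end{gather*}
The vector $(R_1,S_1,R_2,S_2)$ is non-degenerate, because a binary form of degree $p\ge3$ can have arbitrary gradients at two non-parallel points. Sums and differences decouple, and $\Var((S_1\pm S_2)/\sqrt2)=D_\pm$. Gaussian regression gives \eqref{vpm}.

Finally $d_1=b^{-1/2}\partial_{\mathbf t_1}^2H(x)-Y_1$. At $r=0$ the $Y_j$ are independent of each other and of the $S_j$. The first term of $d_1$ then has covariance $0$ with $Y_1$ and $2\tk/b$ with $Y_2$. This gives the conditional mean at $r=0$, and the regression coefficients are smooth in $r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ineq}]
The coefficients of $\xi'$ are non-negative with sum $1$, so $|a|\le|r|\big(1-(1-\kappa)(1-|r|)\big)$. Hence $\chi-1=(r^2-a^2)/s^2\ge(1-\kappa)r^2/2$.

For the second inequality, \eqref{vpm} simplifies to
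\[
N_\pm:=bD_\pm v_\pm=bD_\pm+1-a^2\pm w(1\mp ra).
\]
Put $\nu=(1-ra)/s^2$ and $\nu_0=(1+\chi)/2$. Then $D_+=s^2(\nu+w)$ and $N_+=s^2\big(b(\nu+w)+\chi+w\nu\big)$, while
\[
\nu-\nu_0=\frac{(r-a)^2}{2s^2},\qquad \nu\nu_0-\chi=\frac{(r-a)^2(1+ra)}{2s^4}.
\]
Using $(b+1)(b+\chi)=b^2+2b\nu_0+\chi$, we find
\begin{align*}
2D_+(b+1)(b+\chi)-N_+(2b+1+\chi)&=2s^2\big[(b-w)(\nu\nu_0-\chi)-(\nu-\nu_0)(bw-\chi)\big]\\
&=(r-a)^2N_-/s^2 .
\end{align*}
Consequently
\[
\frac2{v_+}-\frac1v-\frac1{v_r}=\frac{b\,(r-a)^2\,N_-}{s^2(b+1)(b+\chi)\,N_+}\ge0,
\]
since $N_\pm>0$. The substitution $(a,w)\mapsto(-a,-w)$ in this algebraic identity exchanges the two signs, and gives the inequality for $v_-$.

It remains to bound the integral. Its integrand does not depend on $n$ and is continuous on $(-1,1)$. Let $x(t)$ be the unit speed great circle with $x(0)=x$ and $x(t_0)=x'$. Each entry in the last row of $\sqrt b\,\mathcal H_1$ equals $\psi'(0)$, where $\psi(t)=\partial_{e_i}H(x(t))$ or $\psi(t)=\frac d{dt}H(x(t))$. The conditioning includes $\psi(0)=\psi(t_0)=0$. So the conditional variance is at most
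\[
\Var\Big(\psi'(0)-\frac{\psi(t_0)-\psi(0)}{t_0}\Big)\le Ct_0^2 .
\]
Near $r=1$ we thus have $\varpi\le Cs$, together with $D_+\ge s^2$ and $D_-\to2$. The integrand is bounded there.

If $\xi$ is even or odd, then $H(-x)=\pm H(x)$, and the same bound holds near $r=-1$. Otherwise $|\xi'(-1)|<1$, so both $D_\pm$ are positive at $r=-1$. The integrand is then $O(1/s)$, which is integrable.
\end{proof}

\end{document}
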